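# Graph cuts on sparse point clouds: continuum limits down to the percolation threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** García Trillos and Slepčev proved that graph total variation on a random point cloud converges to a weighted total variation when the degrees are much larger than $\log n$. We prove that bounded average degree suffices, in every dimension $d\ge2$. For $\varepsilon$-graphs the threshold is the percolation threshold. For $k$-nearest-neighbour graphs a fixed $k$ is enough. We obtain almost sure $\Gamma$-convergence and compactness on the giant component, and convergence of Cheeger cuts and minimum bisections. The same proof establishes Benjamini's conjecture on the Cheeger constant of supercritical percolation in a box, in all dimensions.

## 1. Introduction

Let $D\subset\mathbb R^d$, $d\ge2$, be a bounded connected open set with Lipschitz boundary. Let $X_1,X_2,\dots$ be i.i.d. with a density $\rho$ that is continuous and positive on $\overline D$. The *$\varepsilon$-graph* on $X_1,\dots,X_n$ joins points at distance at most $\varepsilon$. The *$k$-NN graph* joins two points if either is among the $k$ nearest neighbours of the other.

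Write $\operatorname{Cut}(A)$ for the number of edges with exactly one endpoint in $A$. The Cheeger constant of a finite graph is
$$h(G)=\min\{\operatorname{Cut}(A)/|A| : 0<|A|\le |G|/2\}.$$

### Previous results

García Trillos and Slepčev [1] asked for which graphs the cut is a good notion of perimeter. They proved $\Gamma$-convergence for $\varepsilon$-graphs with $n\varepsilon^d\gg\log n$, or $n\varepsilon^2\gg(\log n)^{3/2}$ in the plane. They suggested that minimizers might converge below the connectivity threshold too [1, §1.2].

Consistency of Cheeger cuts was deduced in [2]. Müller and Penrose [3] treated Cheeger cuts and bisections for $n\varepsilon^d\gg\log n$ in all dimensions. García Trillos [4] treated $k$-NN graphs with $k\gg\log n$, again with a stronger condition in the plane.

With bounded average degree, Braides and Piatnitski [5] obtained a perimeter limit for the Delaunay graph of a homogeneous planar Poisson process. Their identification of the limit relies on planarity. For Dirichlet energies on sparse Poisson clouds see [6, 7]. Those energies have volume order, whereas a cut has surface order and can seek out rare defects.

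For bond percolation on $\mathbb Z^d$ with $p>p_c$, let $\mathbf C_n$ be the largest component of the intersection of the infinite cluster with $[-n,n]^d$. Benjamini conjectured that $n\,h(\mathbf C_n)$ converges almost surely to a positive constant [9, Conjecture 1.1]. Gold proved this for $d=2$ [10]. A modified version, which also counts edges leaving the box and restricts the volume, was proved in [8] for $d=2$ and in [9] for $d\ge3$. To my knowledge the original conjecture has remained open for $d\ge3$.

### New results

Let $\lambda_c$ be the critical intensity for percolation of the $1$-graph on a homogeneous Poisson process. Put $\lambda_n=n\varepsilon_n^d$. We consider four models.

- **(G)** The $\varepsilon_n$-graph, with $\lambda_n\to\lambda<\infty$ and $\lambda\min\rho>\lambda_c$.
- **(G∞)** The $\varepsilon_n$-graph, with $\lambda_n\to\infty$ arbitrarily slowly. We assume $\lambda_n\le\log^2 n$, since larger values are covered by [1, 3].
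- **(K)** The $k$-NN graph, with fixed $k\ge k_0$. Here $k_0$ depends only on $d$ and on a Lipschitz constant $M\ge1$ for the boundary charts. For $C^1$ domains it depends only on $d$.
- **(B)** Bond percolation on $\mathbb Z^d\cap[-n,n]^d$ with $p>p_c$, scaled by $(n+\frac12)^{-1}$ into $D=(-1,1)^d$.

Let $\mathcal C=\mathcal C_n$ be the largest component. With $a_n,b_n,\sigma,m$ as in the table below, define
$$\mu_n=\frac1{b_n}\sum_{x\in\mathcal C}\delta_x,\qquad TV_n(u)=\frac1{a_n}\sum_{\text{edges }xy\text{ of }\mathcal C}|u(x)-u(y)|,$$
$$\mu=m\,dx,\qquad TV(u)=\int_D\sigma\Big(x,\frac{dDu}{d|Du|}\Big)\,d|Du|,$$
with $TV=\infty$ outside $BV(D)$. Write $\mathcal P_n(A)=TV_n(1_A)$ and $\mathcal P(E)=TV(1_E)$.

| Model | $a_n$ | $b_n$ | $\sigma(x,\nu)$ | $m(x)$ |
|---|---|---|---|---|
| (G) | $\varepsilon_n^{1-d}$ | $n$ | $\sigma_{\lambda\rho(x)}$ | $\rho(x)\,\theta(\lambda\rho(x))$ |
| (G∞) | $n^2\varepsilon_n^{d+1}$ | $n$ | $c_d\,\rho(x)^2$ | $\rho(x)$ |
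| (K) | $n^{1-1/d}$ | $n$ | $\sigma^{(k)}\rho(x)^{1-1/d}$ | $\theta^{(k)}\rho(x)$ |
| (B) | $(n+\frac12)^{d-1}$ | $(n+\frac12)^d$ | $\beta_p(\nu)$ | $\theta_p$ |

Each $\theta$ is the fraction of vertices in the infinite component of the corresponding homogeneous model, and $c_d=\frac12\int_{|y|\le1}|y_1|\,dy$. The other surface tensions are constructed in Section 5. In every case $\sigma$ is continuous and strictly positive.

Convergence of functions is in the $TL^1$ sense of [1], after normalizing $\mu_n$ and $\mu$. Thus $u_n\to u$ means $u_n\circ T_n\to u$ in $L^1(\mu)$, where $T_n$ transports normalized $\mu$ to normalized $\mu_n$ and $\int|T_nx-x|\,d\mu\to0$. For sets, $A_n\to E$ is equivalent to weak convergence of $\mu_n|_{A_n}$ to $\mu|_E$.

**Theorem 1.** *In each of the four models, almost surely:*

1. *$\mu_n\to\mu$ weakly.*
2. *$TV_n$ $\Gamma$-converges to $TV$, and $\mathcal P_n$ $\Gamma$-converges to $\mathcal P$.*
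3. *Every sequence with $\|u_n\|_{L^1(\mu_n)}+TV_n(u_n)$ bounded is relatively compact.*

**Theorem 2.** *In each of the four models, almost surely,*
$$\frac{b_n}{a_n}\,h(\mathcal C_n)\longrightarrow\min_{0<\mu(E)\le\mu(D)/2}\frac{\mathcal P(E)}{\mu(E)}\in(0,\infty).$$
*In the three point cloud models, the minimum bisection of the whole graph satisfies, almost surely,*
$$\frac1{a_n}\min_{|A|=\lfloor n/2\rfloor}\operatorname{Cut}(A)\longrightarrow\min\{\mathcal P(E):\ \mu(E)\le\tfrac12,\ \mu(D\setminus E)\le\tfrac12\}.$$
*In both problems the optimal sets, intersected with $\mathcal C_n$, are relatively compact, and every limit point is a continuum minimizer.*

In particular, a fixed number of neighbours gives the same limiting Cheeger problem as $k\gg\log n$, up to a constant factor.

**Corollary 3 (Benjamini's conjecture).** *For every $d\ge2$ and $p>p_c$, almost surely,*
$$n\,h(\mathbf C_n)\longrightarrow\min_{E\subset(-1,1)^d,\ 0<|E|\le2^{d-1}}\ \frac1{\theta_p|E|}\int_{\partial^*E\cap(-1,1)^d}\beta_p(\nu_E)\,d\mathcal H^{d-1}>0.$$

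The threshold in (G) cannot be lowered.

**Proposition 4.** *If $\limsup\lambda_n\min\rho<\lambda_c$, there is a ball $E\Subset D$ that is almost surely the limit of vertex sets with zero cut, with respect to the empirical measure of the whole sample.*

We do not treat the critical case $\lambda\min\rho=\lambda_c$, and we do not determine the best $k_0$.

The main step is the lower bound. We show that any cut of surface order can be reduced to one that lies along large connected sets of boxes. Such sets cannot concentrate on sparse random defects. A cheap cut therefore survives small changes of density and random resampling. Reverse hypercontractivity then implies that cheap cuts are extremely unlikely. No planarity, matching estimate or monotonicity of the graph is used in this step.

## 2. Preliminaries

**Scaling.** Dilate by $L=1/\varepsilon_n$ in (G) and (G∞), by $L=n^{1/d}$ in (K), and by $L=n+\frac12$ in (B). The graph then lives in $\Omega=LD$. Put
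$$r=\lceil\exp\sqrt{\log L}\,\rceil.$$
This exceeds every power of $\log L$ and is $L^{o(1)}$.

In the point cloud models we replace the sample by a Poisson process with $n$ points on average. Its intensity at $Lx$ converges uniformly to $\kappa(x)$, where $\kappa=\lambda\rho$ in (G) and $\kappa=\rho$ in (K).

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(L^{-q})$ for every $q$. The Poisson process has exactly $n$ points with probability at least $c/\sqrt n$. By Borel–Cantelli, w.o.p. events therefore hold almost surely for large $n$ in the original model. We use only countably many sequences of such events.

The graph is a function of independent *inputs* $\omega_z$, $z\in\mathbb Z^d$: the points, or edge states, assigned to the unit cube centred at $z$. The *homogeneous model* is the same construction on all of $\mathbb R^d$ with constant intensity $\kappa$. In (B) it is percolation on $\mathbb Z^d$, and references to $\kappa$ should be ignored.

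Constants may depend on $D,k,p$ and on a compact interval $J$ containing the intensities, with $J\subset(\lambda_c,\infty)$ in (G). Sections 2 and 3 also cover (G∞), with vertex counts divided by $\lambda_n$ and edge counts by $\lambda_n^2$.

Edges are straight segments. For $A,U\subset\mathbb R^d$, let $\operatorname{Cut}(A;U)$ count the edges contained in $U$ with exactly one endpoint in $A$.

For sets of lattice sites, *connected* refers to nearest neighbours, and *$*$-connected* to $\ell^\infty$-neighbours. Diameters of such sets are in $\ell^\infty$. A set of sites in $B(0,L^2)$ is *large* if each of its $*$-components has at least $r$ sites.

**Locality.** Let $\mathcal R(x,t)$ be the event that $B(x,4t)$ contains at most $Ct^d$ vertices and that, in (K), every ball $B(y,t/2)$ with $y\in\Omega\cap B(x,3t)$ contains more than $k$ vertices. Poisson tail bounds and the Lipschitz condition give
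$$\mathbb P(\mathcal R(x,t)^c)\le Ce^{-ct}\qquad(1\le t\le2\operatorname{diam}\Omega).$$

If $v$ is one of the $k$ nearest neighbours of $u$, the open ball about $u$ through $v$ contains at most $k$ vertices. So for $t\ge2$, on $\mathcal R(x,t)$ no edge with length in $[t,2t]$ meets $B(x,t)$. If also $B(x,4t)\subset\Omega$, no longer edge does either, since its ball would contain a ball of radius $t$ centred in $B(x,2t)$. In that case the edges meeting $B(x,t)$ are determined by the configuration in $B(x,4t)$.

Let $Y_z$ be the number of vertices in the unit cube at $z$, plus the sum of $1+\text{length}$ over the edges meeting that cube. If $\mathcal R(z,t')$ holds for all dyadic $t'\ge t\ge d$ in the above range, then $Y_z\le Ct^{2d+1}$. Hence all moments of $Y_z$ are bounded. Also, w.o.p. all edges near $\Omega$ have length $O(\log^2L)$.

We use the following concentration fact. Consider $N\ge\sqrt L$ variables attached to distinct sites. Suppose each depends only on the graph within distance $Cr$ of its site and is bounded by a sum of $O(1)$ nearby $Y_z$. In (K), suppose the sites are at distance much greater than $r$ from $\partial\Omega$. Then for every $\delta>0$,
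$$\text{w.o.p. their sum is within }\delta N\text{ of its mean.}\tag{1}$$
To see this, multiply each variable by the indicator of $\mathcal R(z,Cr)$, which has a negligible effect. The new variables are bounded by $r^C$ and have dependence range $Cr$. Split them into $O(r^d)$ independent families and apply Hoeffding's inequality.

The next lemma is a greedy lattice animal bound in the style of [11].

**Lemma 5.** *Let $t,\ell\ge1$ be integers. Let $(B_z)_{z\in\mathbb Z^d}$ be events of probability at most $\ell^{-d}$, such that those indexed by sites at mutual distance at least $t$ are independent. Let $N\ge\ell$. Outside an event of probability $t^de^{-N/\ell}$, in every $*$-connected set of $N$ sites containing a given site, at most $C_dt^dN/\ell$ of the events occur.*

*Proof.* Splitting the sites into $t^d$ classes reduces to $t=1$. A walk around a spanning tree covers the set by a chain of at most $3N/\ell$ overlapping cubes of side $5\ell$ centred on $\ell\mathbb Z^d$. There are at most $e^{CN/\ell}$ such chains. The number $X$ of events occurring in a given chain satisfies $\mathbb Ee^X\le e^{CN/\ell}$. Apply Markov's inequality and a union bound. ∎

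Apply this to $\mathcal R(z,t)^c$, which has range $O(t)$, with $\ell=t^{5d+3}$ and dyadic $t\in[t_0,\log^2L]$. Failures at larger $t$ are excluded by a union bound. Summing over $t$ gives $\sum_{z\in Z}Y_z^2\le C|Z|$ for all large $Z$, w.o.p. By Cauchy–Schwarz, w.o.p.
$$\sum_{z\in Z'}Y_z\le C\sqrt{|Z'|\,|Z|}\qquad\text{for all large }Z\text{ and all }Z'\subset Z.\tag{2}$$

**Lemma 6.** *Let $\Lambda$ be a cube in $\mathbb Z^d$ and $S\subset\Lambda$.*

*(a) If $S$ separates two sites of $\Lambda\setminus S$, then so does a single $*$-component of $S$.*

*(b) Suppose all $*$-components of $S$ have diameter at most $s\ge1$, and $\Lambda$ has side greater than $3s$. Then one component $\mathcal O$ of $\Lambda\setminus S$ meets every connected subset of $\Lambda$ of diameter greater than $s$.*

*Proof.* For connected $X\subset\Lambda$, the outer boundary of $X$ in any component of $\Lambda\setminus X$ is $*$-connected [12]. For (a), take $X$ to be the component of $\Lambda\setminus S$ containing one of the two sites.

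For (b), let $S_i$ be the $*$-components. The complement of the bounding box of $S_i$ is connected. Let $O_i$ be the component of $\Lambda\setminus S_i$ containing it. By (a), $\mathcal O=\bigcap_iO_i$ is empty or is a component of $\Lambda\setminus S$.

Suppose a connected $X$ of diameter greater than $s$ misses $\mathcal O$. Choose $O_i$ minimal among those not containing $X$. Then $X$ has a site $y\in O_i$ adjacent to $S_i$, and $y\notin O_j$ for some $j\ne i$. The $*$-neighbourhood of $S_i$ is connected, contains $y$ and misses $S_j$, so it misses $O_j$. Hence $O_j\subset O_i\setminus\{y\}$, contradicting minimality. ∎

## 3. The giant component, up to the boundary

Call a vertex *$t$-long* if its component has Euclidean diameter at least $t$. Let $\mathcal U(x,t)$ be the event that

- $B(x,t)$ contains a $t$-long vertex, and
- any two $t$-long vertices in $B(x,2dt)$ are joined by a path in $B(x,Kt)$.

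**Lemma 7.** *For a suitable constant $K\ge3d$, we have $\mathbb P(\mathcal U(x,t)^c)\le C\exp(-t^c)$ for all $x\in\Omega$ and $1\le t\le\sqrt L$. In the homogeneous models this holds for all $t\ge1$.*

*Proof.* We may assume $t$ is large. We use the following known fact about supercritical homogeneous continuum percolation ([13], [14, Proposition 10.13]) and bond percolation ([13, 15]).

> **(PP)** Fix $\alpha\in(0,\frac14]$. With probability at least $1-Ce^{-cs}$, the graph induced on an axis-parallel cube of side $s$ has exactly one component of diameter at least $\alpha s$, and this component has diameter at least $s/2$.

*Model (B).* Apply (PP), with $\alpha$ small, to two cubes in $\Omega$ of side comparable to $t$. One contains $\Omega\cap B(x,3dt)$ and the other is contained in $B(x,t)$.

In the remaining models, either $\partial\Omega$ is far from $x$, or near $x$ we have $\Omega=\{y_d>g(y')\}$ in suitable coordinates, with $g$ $M$-Lipschitz.

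*Models (G) and (G∞).* Split the points into independent *base* points, of constant intensity greater than $\lambda_c$, and *extra* points, of intensity at least $c$.

A *grid cube* has side $2^j$ and corners in $2^{j-1}\mathbb Z^d$. It is *sound* if it lies in $\Omega$ and its base points satisfy (PP) with $\alpha=\frac14$. Its large component is its *core*. If a sound cube contains a sound cube of half its side, their cores are nested. This lets us link cores along chains of cubes, changing size as we go.

We attach long components to cores by exploring in layers. Cover $\Omega\cap B(x,2dt)$ by $O(t^d)$ sets of diameter at most $1$. The vertices in one such set form a clique. Fix one set and put the origin in it. For a small constant $c_1$, let
$$f(y)=\begin{cases}|y|&\text{if }\operatorname{dist}(0,\partial\Omega)\ge c_1t,\\ y_d+2M|y'|&\text{otherwise.}\end{cases}$$
The set $\{f\le c_1t/2\}\cap\Omega\cap B(0,t)$ lies in $B(0,t/4)$. Each of its points $y$ is the apex of a convex cone in $\Omega$, of fixed aperture and length $\sqrt t$, in whose interior $f>f(y)$.

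Reveal the points of $B(0,t)$ in increasing order of $f$. At stage $j\le c\sqrt t$, wait for the first point $y$ with $f(y)>j\sqrt t$ that is adjacent to the clique's component in $\{f\le j\sqrt t\}$. If the clique is $t$-long, such a point appears with $f(y)\le j\sqrt t+C$. The cone at $y$, shortened to length $c\sqrt t$, then lies in $\{f<(j+1)\sqrt t\}$. By the strong Markov property its points are still Poisson.

Along the axis of the cone take a chain of grid cubes whose sides are comparable to their distance from $y$, starting at a large constant side $s_0$. There are boundedly many of each size, so all are sound with probability at least $\frac12$. Independently, with probability at least $c$, the extra points are $\frac14$-dense in the part of the cone within distance $Cs_0$ of $y$. They then join $y$ to the first core.

Thus each stage, with conditional probability at least $c$, joins the clique to the core of a cube of side comparable to $\sqrt t$. The probability that the clique is $t$-long and all stages fail is at most $e^{-c\sqrt t}$.

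Finally, outside an event of probability $Ct^de^{-c\sqrt t}$, all grid cubes in $\Omega\cap B(x,Kt)$ with side in $[c'\sqrt t,\sqrt t]$ are sound, where $c'$ is small. Any two of the cores found above are then linked, by moving up, across and down in the epigraph. Likewise a core inside $B(x,t)$ is linked to one at distance greater than $t$. This proves $\mathcal U(x,t)$.

*Model (K).* Rescale so that the intensity near $x$ lies in $[k,2k]$. The geometric constants below then depend only on $d$ and $M$. Flatten the boundary by the volume-preserving bi-Lipschitz map $(y',y_d)\mapsto(y',y_d-g(y'))$. Tile the half-space by cubes of side $a$ and call their preimages *cells*. Far from the boundary, use ordinary cubes. Cells have diameter at most $\Delta=Ca$.

A cell is *nice* if it is nonempty and at most $k$ vertices lie within distance $2\Delta$ of it. For small $a$, this fails with probability at most $2e^{-ck}$. A vertex in a nice cell is adjacent to all other vertices in that cell and in the neighbouring cells.

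Let $V(z,s)$ be the event that some ball $B(y,s/2)$, with $y\in\Omega$ within distance $Cs$ of cell $z$, contains at most $k$ vertices. For $s\ge b$, a large dyadic constant, its probability is at most $Ce^{-cks}$. Put $t_1=t^{1/(2d+4)}$. Call $z$ *defective* if some cell within distance $Cb$ is not nice, or if $V(z,s)$ occurs for a dyadic $s\in[b,t_1]$.

Apply Lemma 5 to each type of defect, with $\ell=\ell_0s^{d+1}$, taking $s=b$ for the first type. Choose $\ell_0$ so that the resulting proportions sum to less than $1$. Then choose $k_0(d,M)$ so that the probability hypotheses hold for $k\ge k_0$.

Take a cube $\Lambda$ of cells, of side $O(t)$, covering $\Omega\cap B(x,3dt)$, and fix a small $c'>0$. Outside an event of probability $C\exp(-t^c)$, all defective $*$-components in $\Lambda$ have diameter at most $c't$, and no nearby edge is longer than $t_1$.

Let $\mathcal O$ be given by Lemma 6(b). The vertices in its cells are connected to each other and are $t$-long, and one of them lies in $B(x,t)$. Any $t$-long vertex in $B(x,2dt)$ starts a path of diameter at least $t/2$ inside $\Lambda$. Drawn with straight edges in the flattened coordinates, this path meets a cell of $\mathcal O$. The edge that does so has length at most $b$, since no $V(z,s)$ occurs there. Its endpoints are therefore joined to that cell through nice cells. ∎

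W.o.p., $\mathcal U(x,t)$ holds for all $x$ in a fixed $1$-net of $\Omega$ and all integers $t\in[r,\sqrt L]$. As $\Omega$ is connected, the $r$-long vertices then form one component, with at least $c(L/r)^d$ vertices. Every other component has $L^{o(1)}$ vertices. So **$\mathcal C$ is the set of $r$-long vertices**.

**Lemma 8.** *Almost surely $\mu_n\to\mu$ weakly.*

*Proof.* Let $N_z(t)$ count the $t$-long vertices in the unit cube at $z$. On $\mathcal U(z,t)\cap\mathcal U(z,2t)$ we have $N_z(t)=N_z(2t)$. By Lemma 7 and the moment bounds, $\mathbb E[N_z(t)-N_z(r)]$ is small for large fixed $t$, uniformly in large $n$. The same holds in the homogeneous model with $r=\infty$.

For fixed $t$ and $z/L\to x\in D$, locality shows that $\mathbb EN_z(t)$ converges to its homogeneous value. In (G∞) the normalized limit is $\rho(x)$, since every fixed small cube is occupied with probability tending to one.

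Now apply (1) to $N_z(r)$ on the dilates of rational cubes compactly contained in $D$. A boundary layer of width $\beta$ carries mass $O(\beta)$. ∎

The density $m$ is bounded above and away from zero. In (K), the positivity of $\theta^{(k)}$ follows from Lemma 7 by the same dyadic chaining.

## 4. From a cut to a surface

Sections 4–6 concern (G), (K) and (B). Discarding small contours is an idea also used in [5], and controlling cutsets by renormalization appears in [9, 16].

Let $\square_z$ be the closed cube of side $R$ centred at $Rz$. Call $z$ *interior* if $B(Rz,5KR)\subset\Omega$. An interior site is *good* if $\mathcal U(Rz,R)$ and $\mathcal R(Rz,KR)$ hold and every edge meeting $\square_z$ is shorter than $R$.

The dependence range of these events, in lattice units, does not depend on $R$. Their probabilities tend to one as $R\to\infty$. By Lemma 5 we can fix $R$ so that, w.o.p., at least half the sites of every large set of interior sites are good.

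For good $z$ choose an $R$-long vertex $x_z\in B(Rz,R)$. Fix a lattice cube $\Lambda$ whose cubes cover $\Omega$ with a margin.

Let $A$ be any vertex set. Let $S\subset\Lambda$ consist of the sites that are not good, together with those for which $B(Rz,KR)$ contains a cut edge. For $z\notin S$ put $\phi(z)=1_A(x_z)$. By $\mathcal U$, every $R$-long vertex $v\in\square_z$ has $1_A(v)=\phi(z)$. Also, $\phi$ agrees at $*$-adjacent sites outside $S$.

Let $\Sigma$ be the union of the $*$-components of $S$ of diameter greater than $r$. It is nonempty because of the margin. Let $\mathcal O$ be given by Lemma 6(b) for $S\setminus\Sigma$. We note two facts.

- Every site $*$-adjacent to $\Sigma$ lies in $\mathcal O$. Indeed, the $*$-neighbourhood of a $*$-component of $\Sigma$ is connected, has diameter greater than $r$ and misses $S\setminus\Sigma$.
- Two sites of $\mathcal O$ in the same component of $\Lambda\setminus\Sigma$ have the same $\phi$. Indeed, no $*$-component of $S$ separates them, so Lemma 6(a) applies.

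On each component of $\Lambda\setminus\Sigma$, let $\psi$ be this common value. Thus $\psi=\phi$ at sites outside $\Sigma$ that are $*$-adjacent to it. Put $\psi=0$ on $\Sigma$, and define
$$F_A=\bigcup_{\psi(z)=1}\square_z,\qquad W=\bigcup_{z\in\Sigma}\square_z.$$
Then $\partial F_A\subset W$.

**Lemma 9.** *There are constants $C_1,C_2$ such that, w.o.p., the following hold for every $A$.*

*(a) Suppose the $C_1r$-neighbourhood $U^+$ of a set $U$ lies in $\Omega$. Then the sites of $\Sigma$ whose cubes are within distance $2dR$ of $U$ lie in a large set $Z$, with cubes in $U^+$, such that $|Z|\le C\operatorname{Cut}(A;U^+)$. In particular $\operatorname{Per}(F_A;U)\le C\operatorname{Cut}(A;U^+)$ for open $U$.*

*(b) If $B(y,C_2r)\subset\Omega$ contains no cut edge, then $1_{F_A}(y)=1_A(v)$ for some $v\in\mathcal C\cap B(y,C_2r)$.*

*(c) There is a set $A'\subset\mathbb R^d$, differing from $F_A$ only at vertices within distance $R$ of $W$, such that every edge cut by $A'$ is cut by $A$.*

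*Proof.* (a) Restrict $S$ to the sites whose cubes are within distance $C_1r/2$ of $U$. Let $Z$ be the union of the $*$-components of this restriction that contain one of the sites in question. Each has diameter greater than $r$. So at least half the sites of $Z$ are good, and each of these is near a cut edge. A cut edge is near boundedly many sites.

(b) By (a), no cube of $\Sigma$ lies within distance $C_2r/2$ of $y$. So the sites within distance $C_2r/4$ lie in one component of $\Lambda\setminus\Sigma$. By Lemma 6(b), they include a path in $\mathcal O$ whose cubes span a distance at least $2r$. The vertices $x_z$ along this path are connected to each other. They are therefore $r$-long, and $1_A(x_z)=\psi(z)=1_{F_A}(y)$.

(c) Call a vertex *kept* if it lies in $W$, or if it belongs to a component of diameter less than $R$ that has an edge meeting $W$. Let $A'$ agree with $A$ at kept vertices and with $F_A$ everywhere else.

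Consider an edge missing $W$. Its endpoints are both kept or both not kept, and $1_{F_A}$ is constant along it. So it is cut by $A'$ only if it is cut by $A$.

Now consider an edge meeting $W$, with an endpoint $v$ that is not kept. On leaving $W$ towards $v$, the edge passes through a cube outside $\Sigma$ and $*$-adjacent to it. That cube is good, so the edge is shorter than $R$. Hence $v\in\square_z$ for some $z\notin\Sigma$ that is $*$-adjacent to $\Sigma$. As $v$ is not kept, it is $R$-long. Therefore
$$1_A(v)=\phi(z)=\psi(z)=1_{A'}(v).$$
So $A'$ and $A$ agree at both endpoints of the edge. ∎

**Corollary 10.** *Almost surely the following hold.*

*(a) Uniformly over $A\subset\mathcal C$, the quantity $v=\min\{\mu_n(A),\mu_n(\mathcal C\setminus A)\}$ satisfies*
$$v\le C\,\mathcal P_n(A)^{d/(d-1)}+o(1)\,\mathcal P_n(A).\tag{3}$$

*(b) If $\mathcal P_n(A_n)$ is bounded, then along a subsequence $L^{-1}F_{A_n}\to E$ in $L^1(D)$ and $A_n\to E$, for some set $E$ of finite perimeter in $D$.*

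*Proof.* For small $s$ there is a $2$-bi-Lipschitz homeomorphism $\Phi_s$ of $\mathbb R^d$ that moves points by $O(s)$ and maps $D$ to depth at least $cs$ inside $D$. To construct it, compose finitely many maps $x\mapsto x+s\chi_j(x)e_j$. Here $e_j$ is the upward direction of a boundary chart, $\chi_j$ is a smooth cutoff in that chart, and the interiors of the sets $\{\chi_j=1\}$ cover $\partial D$.

Let $\Omega'=L\Phi_{Cr/L}(D)$, with $C$ so large that Lemma 9(a,b) apply throughout $\Omega'$. The relative isoperimetric inequality holds in $\Omega'$ with a uniform constant, and
$$\operatorname{Per}(F_A;\Omega')\le C\operatorname{Cut}(A).$$

For a suitable $C_3$, every ball $B(x,C_3r)$ with $x\in\Omega$ meets $\Omega'$ in volume at least $r^d$. Suppose there is no cut edge within distance $C_4r$ of $x$, with $C_4$ large. By $\mathcal U$, the function $1_A$ is constant on $\mathcal C\cap B(x,(C_2+C_3)r)$. By Lemma 9(b), $1_{F_A}$ takes the same value on $B(x,C_3r)\cap\Omega'$.

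Tile $\Omega$ by cubes of side $r$. Each contains at most $Cr^d$ vertices, and at most $C\operatorname{Cut}(A)$ of them are near a cut edge. Hence for every set $U$, with $Cr$-neighbourhood $\widetilde U$,
$$|A\cap U|\le C|F_A\cap\Omega'\cap\widetilde U|+Cr^d\operatorname{Cut}(A).\tag{4}$$
The same holds for $\mathcal C\setminus A$ and the complement of $F_A$. The isoperimetric inequality now gives (3), since $r^d/L\to0$.

For (b), compactness in $BV$ gives $E$. Let $\alpha$ be a weak limit of $\mu_n|_{A_n}$. By (4), $\alpha\le C1_E\,dx$ and $\mu-\alpha\le C1_{D\setminus E}\,dx$. Thus $\alpha=\mu|_E$. ∎

## 5. Surface tension and the upper bound

Let $Q$ be a closed cube of any orientation, with centre $x$ and a chosen unit face normal $\nu$. Put $H=\{y:(y-x)\cdot\nu<0\}$, and define
$$\tau(Q)=\min_A\Big[\operatorname{Cut}(A;Q)+\#\{\text{edges }uv:\ u\in Q\cap(A\triangle H),\ v\notin Q\}\Big].$$
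Taking $A=H$ shows that $\mathbb E\tau(Q)^2\le Cs^{2d-2}$ if $Q$ has side $s\ge1$.

**Gluing.** Let $Q_i$ be disjoint cubes of side $s$, with half-spaces $H_i$. Suppose a set $E$ agrees with $H_i$ on each $Q_i$. Replace $E$ inside each $Q_i$ by a minimizer for $\tau(Q_i)$.

An edge cut by the resulting set is either counted in some $\tau(Q_i)$, or is cut by $E$ and contained in no $Q_i$. An edge of the second kind meets $\partial E$. Either it is longer than $\sqrt s$, or it meets $\partial E$ outside the concentric cubes $Q_i^-$ of side $s-2\sqrt s$.

**The limit.** In the homogeneous model, for cubes $Q,Q'$ with sides $S\ge s\ge1$ and normals $\nu,\nu'$, we claim
$$\frac{\mathbb E\tau(Q)}{S^{d-1}}\le\frac{\mathbb E\tau(Q')}{s^{d-1}}+C\Big(s^{-1/2}+|\nu-\nu'|+\frac sS\Big).\tag{5}$$

We may assume the bracket is small. Take a grid in $\nu'^\perp$, aligned with $Q'$, with spacing $s+2d$. Project it along $\nu'$ onto $\partial H$. Within distance $\sqrt d$ of each projected point, centre a $\mathbb Z^d$-translate $Q_i$ of $Q'$. Retain the translates that lie inside $Q$ at distance at least $s$ from $\partial Q$. They are disjoint, and there are at most $(S/s)^{d-1}$ of them.

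Glue, with $E$ equal to $H_i$ in $Q_i$ and to $H$ elsewhere. The set $(\partial E\cap Q)\setminus\bigcup Q_i^-$ meets at most
$$C(s^{-1/2}+|\nu-\nu'|+s/S)S^{d-1}$$
unit cubes. Edges longer than $\sqrt s$ that meet some $Q_i$ have expected number at most $Ce^{-c\sqrt s}S^{d-1}$. These include all edges contributing to the boundary term of $\tau(Q)$. This proves (5).

Letting $S\to\infty$ and then $s\to\infty$ shows that
$$\sigma_\kappa(\nu)=\lim_{S\to\infty}\mathbb E\tau(Q)/S^{d-1}$$
exists, uniformly over cubes with normal $\nu$. It is bounded, even, and Lipschitz in $\nu$.

In (B) this defines $\beta_p(\nu)$. In (G) and (K) it is independent of $\nu$, by rotation invariance. In (K), scaling gives $\sigma_\kappa=\sigma^{(k)}\kappa^{1-1/d}$. Setting $\sigma(x,\nu)=\sigma_{\kappa(x)}(\nu)$ gives the table in Section 1.

Call a bounded polyhedron $E$ *admissible* if $\mathcal H^{d-1}(\partial E\cap\partial D)=0$.

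**Lemma 11.** *For admissible $E$, almost surely there are sets $A_n\to E$ with $\limsup\mathcal P_n(A_n)\le\mathcal P(E)$.*

*Proof.* Along each face of $LE$, centre cubes of side $s$ on a grid of spacing $s+1$. Retain those in $\Omega$ at distance at least $\beta L$ from $\partial\Omega$ and from the other faces. Glue, and intersect the resulting set with $\mathcal C$. This set agrees with $LE$ on $\mathcal C$ away from a bounded neighbourhood of $L\partial E$, so it converges to $E$.

Apply (2), with $Z$ the set of unit cubes meeting $L\partial E$. The cut edges not counted in $\sum\tau(Q_i)$ number at most $\delta L^{d-1}$, where $\delta\to0$ as $\beta\to0$ and $s\to\infty$. Here admissibility controls the part near $\partial\Omega$, and the length weights in $Y_z$ control the edges longer than $\sqrt s$.

By (1), $\sum\tau(Q_i)$ is within $o(L^{d-1})$ of its mean. By locality and the moment bounds, $\mathbb E\tau(Q_i)$ differs by $o(1)$, uniformly in $i$, from its homogeneous value at the local intensity. For the same reasons, that value is continuous in the intensity.

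Let $n\to\infty$. Then let $\beta\to0$ and $s\to\infty$, using dominated convergence on $\partial E\cap D$. A diagonal argument finishes the proof. ∎

Take constant density, and let $E\cap D$ be a half-space section of $D$ with normal $\nu$. Lemma 11 and (3) then show that $\sigma_\kappa(\nu)>0$.

## 6. The lower bound

We need a form of reverse hypercontractivity, due in this generality to Mossel, Oleszkiewicz and Sen [17]. We include a short proof.

**Lemma 12.** *Let $\omega$ have independent coordinates. Obtain $\omega'$ by resampling each coordinate independently with probability $\eta\in(0,1]$. For $f,g$ with values in $[0,1]$ and $q=2/\eta^2$,*
$$\mathbb E[f(\omega)g(\omega')]\ge(\mathbb Ef\,\mathbb Eg)^q.$$

*Proof.* It suffices to prove $\mathbb E[f(\omega)^qg(\omega')^q]\ge(\mathbb Ef\,\mathbb Eg)^q$ for bounded $f,g\ge0$. This passes from one coordinate to finitely many by conditioning, and to countably many by approximation.

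For one coordinate, normalize so that $\mathbb Ef=\mathbb Eg=1$. Put
$$a_\pm=\|(f-1)_\pm\|_2,\qquad b_\pm=\|(g-1)_\pm\|_2,\qquad w=a_-b_++a_+b_-.$$
By convexity, $\mathbb E(fg)^q\ge1+q(\mathbb Efg-1)\ge1-qw$.

For $x\ge0$ and $q\ge2$,
$$x^q\ge1+q(x-1)+(q-1)\big[(x-1)_-^2+\tfrac q2(x-1)_+^2\big].$$
This follows from Bernoulli's inequality for $x^{q-1}$ when $x\le1$, and from Taylor's formula when $x\ge1$. Taking expectations and using the arithmetic–geometric mean inequality gives
$$\mathbb Ef^q\,\mathbb Eg^q\ge1+(q-1)\sqrt{2q}\,w.$$
Average the two bounds with weights $1-\eta$ and $\eta$. The result is at least $1$, because $\eta(q-1)\sqrt{2q}=2(q-1)\ge q$. ∎

**Proposition 13.** *For every $\delta>0$ there is $\eta>0$ with the following property. Let $Q=LQ_0$, where $Q_0\subset D$ is any fixed closed cube. Let $Q$ have side $\ell$, normal $\nu$ and half-space $H$. Suppose that for large $n$ the intensity on $Q$ is within $\eta$ of some $\kappa\in J$. Then, w.o.p., every vertex set $A$ with $|(F_A\triangle H)\cap Q|\le\eta\ell^d$ satisfies*
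$$\operatorname{Cut}(A;Q)\ge(\sigma_\kappa(\nu)-\delta)\,\ell^{d-1}.$$

*Proof.* Let $\mathcal A$ be the event that some $A$ violates the conclusion. Couple the actual inputs $\omega$ with homogeneous inputs $\omega^0$ of intensity $\kappa$, independently across sites, so that each input inside $Q$ differs with probability at most $\eta$. In (B) they agree. Obtain $\omega'$ from $\omega^0$ as in Lemma 12, using fresh randomness. Write $G$ for the actual graph, $G'$ for the graph of $\omega'$, and $\tau'$ for $\tau(Q)$ in $G'$.

We show that, w.o.p.,
$$\mathcal A\quad\text{implies}\quad\tau'\le(\sigma_\kappa(\nu)-\delta/2)\,\ell^{d-1}.\tag{6}$$

Fix a small $\beta>0$. Let $Q_s$ be the cube of side $s$ concentric with $Q$. Let $A$ be a violating set, and take $A'$ from Lemma 9(c).

Apply Lemma 9(a) to $U=Q_{(1-\beta)\ell}$, then thicken and subdivide the resulting cubes. This gives a large set $Z$ of unit cubes, within distance $o(\ell)$ of $U$, that covers all points of $U$ within distance $R$ of $W$. It satisfies $|Z|\le C\ell^{d-1}$, with $C$ independent of $Q_0$, $\beta$ and $\eta$.

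Call a unit cube $z$ a *defect* if $\mathcal R(z,t)$ fails for $\omega'$, or if $\omega$ and $\omega'$ differ in a unit cube meeting $B(z,4t)$. A cube that is not a defect meets the same edges in $G$ and in $G'$. Defects have dependence range $O(t)$ and probability at most $Ce^{-ct}+Ct^d\eta$.

Choose $t$ large and then $\eta$ small. By Lemma 5, w.o.p. every large set in this region has a proportion of defects at most $\beta^2$. By (2) for $G'$, the defects of $Z$ meet at most $C\beta\ell^{d-1}$ edges of $G'$.

For $s\in[(1-2\beta)\ell,(1-\beta)\ell]$, use
$$A_s=(A'\cap Q_s)\cup(H\setminus Q_s)$$
as a competitor for $\tau'$. Edges have length $o(\ell)$, so its boundary term vanishes. Each edge of $G'$ in $Q$ cut by $A_s$ is of one of four kinds.

1. *It lies in $Q_s$ and belongs to $G$.* Then $A$ cuts it. There are at most $\operatorname{Cut}(A;Q)$ such edges.

2. *It lies in $Q_s$ and does not belong to $G$.* Since $A'$ cuts it, it comes within distance $R$ of $W$. So it meets a defect of $Z$. There are at most $C\beta\ell^{d-1}$ such edges.

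3. *It is cut by $H$ and is not contained in $Q_s$.* Then it meets one of $C\beta\ell^{d-1}$ unit cubes along $\partial H\cap Q$. By (2) there are at most $C\sqrt\beta\,\ell^{d-1}$ such edges.

4. *It joins some $u\in Q_s\cap(A'\triangle H)$ to some $v\notin Q_s$.* A given edge does this for a set of $s$ of measure at most $2|u-v|$. The set $U\cap(A'\triangle H)$ meets at most $\eta\ell^d+C\ell^{d-1}$ unit cubes. Apply (2) to these, as a subset of all unit cubes meeting $Q$. Averaged over $s$, there are at most $C\beta^{-1}\sqrt\eta\,\ell^{d-1}$ such edges.

Choosing $\beta$ small, and then $\eta$ small, proves (6).

Let $g$ be the indicator that $\tau'>(\sigma_\kappa(\nu)-\delta/2)\ell^{d-1}$. Since $\mathbb E\tau'/\ell^{d-1}\to\sigma_\kappa(\nu)$ and $\mathbb E\tau'^2\le C\ell^{2d-2}$, Cauchy–Schwarz gives $\mathbb Eg\ge c\delta^2$. Apply Lemma 12 with $f(\omega^0)=\mathbb P(\mathcal A\mid\omega^0)$:
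$$\big(c\delta^2\,\mathbb P(\mathcal A)\big)^{2/\eta^2}\le\mathbb P\big(\mathcal A\cap\{g(\omega')=1\}\big).$$
By (6), the right side decays faster than every power of $L$. Hence so does $\mathbb P(\mathcal A)$. ∎

**Continuity of $\sigma$.** Only (G) remains. Let $D$ be the unit cube, with constant intensity $\kappa'\in J$ satisfying $|\kappa'-\kappa|<\eta$. Apply Proposition 13 to the sets that Lemma 11 gives for half the cube, with $Q_0$ almost filling $D$. Corollary 10(b) verifies the hypothesis on $F_A$. We get $\sigma_{\kappa'}\ge\sigma_\kappa-\delta$. The roles of $\kappa$ and $\kappa'$ can be exchanged.

**Lemma 14.** *Almost surely, $A_n\to E$ implies $\liminf\mathcal P_n(A_n)\ge\mathcal P(E)$.*

*Proof.* Almost surely, Proposition 13 applies for all rational $\delta>0$ and all sufficiently small cubes from a countable dense family, with $\kappa$ the limiting intensity at the centre.

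Pass to a subsequence realizing the liminf, which we may assume finite. By Corollary 10, $E$ has finite perimeter and $L^{-1}F_{A_n}\to E$. Put mass $1/a_n$ at the midpoint of each cut edge, scaled back to $D$. Let $\xi$ be a subsequential weak limit of these measures.

Let $x\in\partial^*E\cap D$. Let $Q^a$ be a cube of side $a$ centred at $x$, with normal $\nu_E(x)$ and half-space $H$. By De Giorgi's theorem, as $a\to0$,
$$|(E\triangle H)\cap Q^a|=o(a^d),\qquad\mathcal H^{d-1}(\partial^*E\cap Q^a)\sim a^{d-1}.$$
Approximate $Q^a$ from inside by cubes of the countable family. Proposition 13 and the continuity of $\sigma$ give
$$\liminf_{a\to0}\xi(Q^a)/a^{d-1}\ge\sigma(x,\nu_E(x)).$$
Differentiation of measures yields $\xi\ge\sigma(x,\nu_E)\,\mathcal H^{d-1}|_{\partial^*E\cap D}$. Compare total masses. ∎

## 7. Slowly diverging degrees

We prove Corollary 10 and Lemmas 11 and 14 for (G∞). We use [1, Theorem 4.1 and Remark 4.3]: on a bounded Lipschitz domain $D'$, the functionals
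$$\frac1{2\varepsilon^{d+1}}\iint_{D'\times D',\ |x-y|\le\varepsilon}|u(x)-u(y)|\rho(x)\rho(y)\,dx\,dy\tag{7}$$
converge to $c_d\int_{D'}\rho^2\,d|Du|$ as $\varepsilon\to0$, both pointwise and in the sense of $\Gamma$-convergence in $L^1$.

Lemma 11 follows by taking $A_n=\mathcal C\cap LE$ and using (1).

For the rest, repeat Section 4 with a *small* fixed side $R=\gamma$. Put $w_z=\int_{\square_z}\rho(x/L)\,dx$. Call $z$ *good* if $B(\gamma z,10)\subset\Omega$ and $\square_z$ contains at least $(1-\gamma)\lambda_nw_z$ vertices. By Lemma 5, w.o.p. any fixed positive proportion bounds the proportion of bad sites in large sets away from the boundary.

Given $A$, choose a uniformly random vertex $x_z$ in each good cube, independently, and put $\phi(z)=1_A(x_z)$. Let
$$\mathcal E=\sum w_zw_{z'}|\phi(z)-\phi(z')|,$$
summed over unordered pairs of good sites with centres within distance $1-\sqrt d\,\gamma$. The vertices of two such cubes are all adjacent. Taking expectations over the choice, we can therefore fix the $x_z$ so that
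$$\mathcal E\le(1-\gamma)^{-2}\lambda_n^{-2}\operatorname{Cut}(A)=(1-\gamma)^{-2}L^{d-1}\mathcal P_n(A).$$

Call a site *singular* if it is not good, or if it is $*$-adjacent to a good site with a different $\phi$. Let $S$ consist of the sites whose centres are within distance $2$ of the centre of a singular site. Define $\Sigma,\psi,F_A$ as before.

The proofs of Lemma 9(a,b) apply. In (a), the $2$-neighbourhood of $Z$ contains at least $c|Z|$ singular sites, of which $o(|Z|)$ are bad. This gives both the local bound and $|Z|\le C\mathcal E$. Corollary 10 follows as before. The error in (3) is now $O(r^d\lambda_n^2/L)\,\mathcal P_n(A)$.

For Lemma 14, let $A_n\to E$ with $\mathcal P_n(A_n)$ bounded, and fix a Lipschitz domain $D'\Subset D$. Redefine $\psi=\phi$ at the good sites of $\Sigma$. This changes $O(L^{d-1})$ cubes near $LD'$, so the rescaled $\psi$ still converges to $1_E$ in $D'$.

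Suppose $\psi(z)\ne\psi(z')$ for two sites near $LD'$ with centres within distance $1-\sqrt d\,\gamma$. Let $B$ be the set of sites with centres within distance $1$ of $\gamma z$.

Then $B$ contains a singular site. Otherwise $\phi$ would be constant on $B$. So would $\psi$, because either $B$ misses $\Sigma$, or every component of $B\setminus\Sigma$ contains a site adjacent to $\Sigma$.

Hence $B\subset S$. As $\psi$ is not constant on $B$, in fact $B\subset\Sigma$. So either the pair is counted in $\mathcal E$, or it contains one of the $o(L^{d-1})$ bad sites of $\Sigma$ near $LD'$.

Apply the $\Gamma$-liminf inequality for (7) to the rescaled $\psi$, with $\varepsilon=(1-2\sqrt d\,\gamma)/L$. We obtain
$$(1-\gamma)^{-2}\liminf\mathcal P_n(A_n)\ge(1-2\sqrt d\,\gamma)^{d+1}\,c_d\int_{\partial^*E\cap D'}\rho^2\,d\mathcal H^{d-1}.$$
Let $\gamma\to0$ and let $D'$ exhaust $D$.

## 8. Proofs of the main results

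**Proof of Theorem 1.** Part 1 is Lemma 8.

*Sets.* Lemma 14 is the liminf inequality. Since $D$ is Lipschitz, every set of finite perimeter in $D$ is a limit of admissible polyhedra, in $L^1(D)$ and in perimeter. To see this, extend its indicator by [18, Proposition 3.21], approximate by piecewise affine functions, and take level sets. By Reshetnyak's continuity theorem [18, Theorem 2.39], $\mathcal P$ converges too. By separability of $L^1(D)\times\mathbb R$, a countable family of polyhedra suffices. Lemma 11 and a diagonal argument give the limsup inequality.

*Functions.* Both $TV_n$ and $TV$ satisfy the coarea formula. If $u_n\to u$, then along a subsequence $\{u_n>t\}\to\{u>t\}$ for almost every $t$. Fatou's lemma gives the liminf inequality.

For the limsup inequality, let $u\in BV(D)$ and $s>0$. Choose $t_0$ with
$$s\sum_{j\in\mathbb Z}\mathcal P(\{u>t_0+js\})\le TV(u).$$
As $s\to0$, finite partial sums of $s\sum_j1_{\{u>t_0+js\}}$, plus constants, approximate $u$ in $L^1$. Use a recovery sequence for each level set, the subadditivity of $TV_n$, and a diagonal argument.

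*Compactness.* For $t\ge T$, the mass $v=\mu_n(u_n>t)$ is at most $C/T$. For large $T$, (3) then gives
$$v\le(CT^{-1/d}+o(1))\,\mathcal P_n(\{u_n>t\}).$$
Integrating over $t$, and repeating for $-u_n$, we get
$$\limsup_n\int(|u_n|-T)_+\,d\mu_n\le CT^{-1/d}.$$

It therefore suffices to treat $|u_n|\le T$. Divide $[-T,T]$ into intervals of length $s$. In each, choose a level whose superlevel set has $\mathcal P_n\le C/s$. These finitely many sequences of sets are relatively compact by Corollary 10, and they determine $u_n$ to within $2s$. So $(u_n\circ T_n)$ is totally bounded in $L^1(\mu)$. ∎

**Proof of Theorem 2.** *Cheeger cuts.* Recovery sequences show that $\limsup(b_n/a_n)h(\mathcal C_n)$ is at most the continuum infimum. So optimal sets $A_n$, of mass $v_n$, satisfy $\mathcal P_n(A_n)\le Cv_n$. By (3),
$$v_n\le Cv_n^{d/(d-1)}+o(1)v_n,$$
and hence $v_n\ge c>0$. Compactness and the liminf inequality now give the matching lower bound, and show that every limit point is a minimizer. The minimum is positive by the relative isoperimetric inequality in $D$.

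*Bisections.* If $A$ is a bisection, then $\operatorname{Cut}(A\cap\mathcal C)\le\operatorname{Cut}(A)$, and both parts of $\mathcal C$ have at most $\lceil n/2\rceil$ vertices. Compactness and the liminf inequality give the lower bound.

Conversely, let $E$ satisfy the two constraints and let $A_n$ be a recovery sequence. Suppose $|A_n|>\lfloor n/2\rfloor$ for infinitely many $n$. Then $\mu(E)=\frac12$ and the excess is $o(n)$. Choose a cube of arbitrarily small side $a$ in which $E$ has positive measure. Remove vertices of $A_n$ from this cube, in order of their first coordinate, until the excess is gone. Every new cut edge meets the boundary of a box inside the cube. By (2), the extra cost is at most $Ca^{d-1}a_n$. Treat an excess of $|\mathcal C\setminus A_n|$ over $\lceil n/2\rceil$ in the same way.

Now add the other components one at a time until $|A_n|=\lfloor n/2\rfloor$, splitting at most one of them. This costs $L^{o(1)}$ edges. Letting $a\to0$ gives the upper bound, and with it the assertion about limit points. ∎

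**Proof of Corollary 3.** A fixed vertex of the infinite cluster is joined to the boundary of every sufficiently large box. It is therefore $r$-long and belongs to $\mathcal C_n$. So $\mathcal C_n=\mathbf C_n$ for large $n$. Apply Theorem 2, with $b_n/a_n=n+\frac12$. ∎

**Proof of Proposition 4.** Choose a ball $B\subset D$ on which $\lambda_n\rho\le\kappa<\lambda_c$ for large $n$, and a ball $E\Subset B$. Subcritical components have exponentially decaying diameter tails [14, Chapter 10]. So almost surely, for large $n$, every component meeting $E$ has diameter at most $\varepsilon_n\log^2n=o(1)$. The union of these components has zero cut and converges to $E$. ∎
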